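\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint,enumerate}
\usepackage[margin=1.1in]{geometry}

\newcommand{\R}{{\mathbb R}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cJ}{{\mathcal J}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\e}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\vt}{\vartheta}
\newcommand{\pp}{{\mathfrak p}}
\newcommand{\dn}{\partial_{\mathbf n}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\Span}{\operatorname{span}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
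\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\title[Constraint maps: generic regularity]{Constraint maps with free boundaries:\\ generic regularity in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider critical points of the Dirichlet energy among maps from a domain in $\R^n$ into the exterior of a positively curved convex obstacle in $\R^m$. For all $n,m\geq2$ we prove that, for generic boundary values, the free boundary of every continuous solution is a smooth hypersurface: it contains neither singular points of obstacle type nor branch points. The exceptional boundary values form a set of codimension one, and this is optimal. Generic regularity for constraint maps was conjectured by Figalli, Kim and Shahgholian for $n\leq4$. As the system has no comparison principle, the proof is by transversality. Its main ingredient is a weighted estimate for the difference of two solutions, valid at the critical homogeneity two.
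\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{sec:intro}

The aim of this paper is to show that singularities of the free boundary of a constraint map are exceptional, whatever the dimensions of the domain and of the target.

Let $\Omega\subset\R^n$, $n\geq2$, be a bounded smooth domain. Let $M\subset\R^m$, $m\geq2$, be a smooth domain whose complement, the \emph{obstacle}, is convex with positive principal curvatures. The model obstacle is a ball. Minimizers of
$$
\int_\Omega|Du|^2\,dx,\qquad u\in W^{1,2}(\Omega;\overline M),
$$
are weak solutions of
\begin{equation}\label{eq:main}
\Delta u=-\nabla^2\rho_u(Du,Du)\,\nabla\rho_u\,\chi_{\{u\in\partial M\}}\quad\text{in }\Omega,
\end{equation}
where $\rho$ is the signed distance to $\partial M$, positive in $M$; see \cite{Duz}. They are continuous outside a closed set of dimension at most $n-3$ \cite{DF}. A solution is a harmonic function where it lies in $M$, and a harmonic map into $\partial M$ inside the contact set $\{u\in\partial M\}$. The interface $\Omega\cap\partial\{u\in M\}$ is the \emph{free boundary}.

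The study of this interface was taken up again by Figalli, Kim and Shahgholian \cite{FKS}, who proved that for continuous solutions it is $C^\infty$ near its regular points. The remaining points are of two kinds. Some are modelled on the singular points of the scalar obstacle problem \cite{Caf}, which can form wild sets \cite{Sch2}. The others are \emph{branch points}, where $Du=0$ and the obstacle problem solved by $\rho\circ u$ degenerates. Figalli, Guerra, Kim and Shahgholian \cite{FGKS} showed that branch points occur on free boundaries even when the obstacle is a ball, and that they produce new singularities.

For the scalar problem, Schaeffer \cite{Sch1} conjectured that singular points are generically absent. This was proved by Monneau \cite{Mon} for $n=2$, by Figalli, Ros-Oton and Serra \cite{FRS} for $n\leq4$, and in a recent preprint of Sunghoon Kim \cite{Kim} for $n=5$. In \cite[Section 2.2]{FKS} it is conjectured that the same holds for constraint maps when $n\leq4$, with no restriction on $m$. The scalar proofs just quoted work with monotone families of solutions, which are not available for \eqref{eq:main}, and they do not cover branch points. As far as we know, the conjecture was open even for $n=2$.

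We prove it for continuous solutions and the obstacles described above, and we remove the restriction on $n$. The argument follows the pattern of the Sard--Smale theorem \cite{Sma}. That pattern has been used to rule out isolated conical singularities of minimal submanifolds \cite{LW,CLW} and of harmonic maps \cite{Li}, by counting the Jacobi fields that decay slowly. Here the singular points need not be isolated, the solutions need not depend differentiably on the data, and in the main case there is no spectral gap between slow and fast decay.

The paper is organized as follows. Section \ref{sec:main} contains the results and an outline of the proof, and Section \ref{sec:prelim} fixes the setting. In Section \ref{sec:jacobi} we study the linearized problem. Section \ref{sec:scalar} contains two estimates for differences of solutions of scalar obstacle problems. They are applied to constraint maps in Section \ref{sec:trans}, and the main results are proved in Section \ref{sec:proof}. Two lemmas are proved in the appendices.

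\section{Main results}\label{sec:main}

Throughout, $\Omega$ and $M$ are as in the introduction. A \emph{continuous constraint map} is a weak solution $u\in W^{1,2}(\Omega;\overline M)\cap C(\overline\Omega)$ of \eqref{eq:main}. It need not be minimizing, nor be determined by its boundary values. Regular and singular free boundary points are defined as in \cite{FKS}, see Definition \ref{def:FB}; branch points count as singular.

\subsection{Generic regularity of the free boundary}
Fix $k\in\{2,3,\dots,\infty\}$, and let $\cG:=C^k(\partial\Omega;M)$. This is an open subset of $C^k(\partial\Omega;\R^m)$, dense in $C^k(\partial\Omega;\overline M)$. Let $\cB\subset\cG$ consist of the boundary values of those continuous constraint maps that have at least one singular free boundary point.

Recall from \cite{HSY} that a Borel set is \emph{shy} if all its translates are null for some compactly supported probability measure. Subsets of such sets are also called shy, and their complements are \emph{prevalent}. Countable unions of shy sets are shy.

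\begin{thm}\label{thm:main}
Let $n,m\geq2$. The set $\cB$ is covered by countably many closed sets $\cB_i\subset C^k(\partial\Omega;\R^m)$ with the following property. There is a subspace $F_i\subset C^\infty(\partial\Omega;\R^m)$, of finite dimension $N_i\geq1$, such that the intersection of $\cB_i$ with any translate of $F_i$ is a Lipschitz image of a bounded subset of $\R^{N_i-1}$. In particular, $\cB$ is meager and shy.
\end{thm}

\begin{cor}\label{cor:smooth}
For a residual and prevalent set of $\vp\in\cG$, every continuous constraint map $u$ with boundary values $\vp$ has the following properties. Its free boundary is a compact $C^\infty$ hypersurface, possibly empty, on which $Du\neq0$, and $u$ is $C^\infty$ up to this hypersurface from both sides.
\end{cor}

When $n=2$ and the obstacle is compact, minimizers are continuous in $\overline\Omega$ \cite{Mor,Hil}. So for generic data the free boundary of every minimizer is a finite union of disjoint smooth closed curves.

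The codimension estimate also controls one-parameter families, with no monotonicity assumption.

\begin{cor}\label{cor:path}
Let $t\mapsto\vp_t$ be a $C^1$ path from $[0,1]$ to $C^k(\partial\Omega;\R^m)$. For a prevalent set of $\vp\in C^k(\partial\Omega;\R^m)$, there are at most countably many $t$ such that $\vp+\vp_t\in\cB$.
\end{cor}

\begin{rem}
As in \cite{FKS}, we only treat continuous maps. For $n\geq3$ a minimizer may have discontinuities, which for compact obstacles lie in the interior of the contact set \cite{FGKS}. Theorem \ref{thm:main} makes no assertion about such a minimizer. Nor do we treat nonconvex obstacles: we use convexity to connect every component of $\{u\in M\}$ to $\partial\Omega$.
\end{rem}

\subsection{Heuristic discussion}
We mark a singular point by its position and, in some cases, by a direction. If the marking has $d$ parameters, we show that a singularity with a given marking imposes at least $d+1$ conditions on the solution.

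Suppose that the blowup of $w=\rho\circ u$ at the origin is a quadratic polynomial of rank at least two. The contact set then has small capacity, so the difference $v$ of two such functions $w$ is nearly harmonic at all scales. As $v=O(|x|^2)$, its affine part is constrained. This gives $n+1$ conditions, against $d=n$.

If the blowup is a multiple of $x_n^2$, the contact set is close to a hyperplane, and its capacity may be anything. All we know is that $v$ is nearly harmonic off the hyperplane, and that $v\Delta v\geq0$ up to an error. We include the normal direction in the marking, so $d=2n-1$, and we need $n$ conditions on each side of the hyperplane. For the Neumann condition they correspond to the modes $1,x_1,\dots,x_{n-1}$, and the next mode has degree two. For the Dirichlet condition they correspond to $x_n,x_1x_n,\dots,x_{n-1}x_n$, which already reach degree two. Thus only the homogeneity two can work in all cases. It does work, because
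$$
\int_{\R^n_+}\frac{|Dv|^2}{|x|^{n+2}}\,dx\geq(2n+4)\int_{\R^n_+}\frac{v^2}{|x|^{n+4}}\,dx
$$
for \emph{harmonic} $v$ for which both sides are finite, with no boundary condition at all. Lemma \ref{lem:half} is a stable form of this inequality.

At a branch point, the vanishing of $Du$ gives $n$ conditions. The missing ones come from the Hessian if it is degenerate, and otherwise from the fact that the point lies on the free boundary.

A Runge theorem shows that these local conditions can be violated by changing the boundary values. Finally, the lack of differentiability is handled by refining the topology on the set of solutions. The finer topology is still second countable, and that is all the covering argument needs.

\subsection{Optimality of the codimension: an example}

\begin{ex}
Let $\cG_0\subset\cG$ be the open set of data whose harmonic extension takes values in $M$, and let $\vp\in\cG\cap\partial\cG_0$. The harmonic extension $u$ of $\vp$ takes values in $\overline M$ and touches $\partial M$. Almost everywhere on the contact set we have $0=\Delta(\rho\circ u)=\nabla^2\rho_u(Du,Du)$, and hence $Du=0$. As $u$ is analytic and nonconstant, the contact set is null. So $u$ solves \eqref{eq:main}, and none of its free boundary points is regular. Therefore every path in $\cG$ that leaves $\cG_0$ meets $\cB$, and the codimension in Theorem \ref{thm:main} cannot be improved.
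\end{ex}

\section{Preliminary analysis}\label{sec:prelim}

\subsection{Notation and terminology}
We write $D$ for derivatives in the domain, $\nabla$ for derivatives in the target, $H^1=W^{1,2}$, and
$$
|f|_s:=\Big(\fint_{B_s}|f|^2\Big)^{1/2}.
$$
An $H^1$ function \emph{vanishes on} a closed set $E$ if it is zero quasi-everywhere on $E$. A function in $H^1_0(U)$ has this property exactly when it belongs to $H^1_0(U\setminus E)$ \cite[Theorem 9.1.3]{AH}.

By convexity, $\rho$ and the nearest point projection $\Pi$ onto $\partial M$ are smooth near $\overline M$. We extend them smoothly to $\R^m$. For a solution $u$ of \eqref{eq:main} we set
$$
w:=\rho\circ u,\quad V:=\Pi\circ u,\quad\nu:=\nabla\rho_u,\quad g:=\nabla^2\rho_u(Du,Du),
$$
and $\Lambda:=\{w=0\}$, $\mu:=g\chi_\Lambda$. Thus $\Delta u=-\mu\nu$ and $u=V+w\nabla\rho_V$. Since $\nabla^2\rho_u\nu=0$ and the curvatures are positive,
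\begin{equation}\label{eq:g}
g=\mathsf B_u(DV,DV)\geq c|DV|^2,
\end{equation}
where $\mathsf B$ is a smooth field of bilinear forms and $c>0$ depends on the range of $u$.

\begin{defn}\label{def:FB}
A point $x_0\in\Omega\cap\partial\{w>0\}$ is \emph{regular} if $g(x_0)>0$ and
$$
\limsup_{s\to0}s^{-1}\min\diam(\Lambda\cap B_s(x_0))>0,
$$
where $\min\diam$ is the least width of a slab containing the set. Otherwise it is \emph{singular}.
\end{defn}

\subsection{Known results}

\begin{thm}[{\cite[Theorems 2.1, 2.2 and Appendix A]{FKS}}]\label{thm:FKS}
A continuous weak solution of \eqref{eq:main} is locally $C^{1,1}$. Moreover $V\in C^2$, and
\begin{equation}\label{eq:wV}
\Delta w=g\chi_{\{w>0\}},\qquad\Delta V=\nabla^2\Pi_u(Du,Du).
\end{equation}
Near a regular point the free boundary is a $C^\infty$ hypersurface separating $\Lambda$ from $\{w>0\}$, and $u$ is $C^\infty$ up to it from both sides.
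\end{thm}

From now on, continuous constraint maps have boundary values in $\cG$. Then $\Lambda\Subset\Omega$, so $u$ is harmonic near $\partial\Omega$ and $u\in C^1(\overline\Omega)$. Since $w$ is subharmonic, every component of $\Omega\setminus\Lambda$ reaches $\partial\Omega$.

We use two more standard facts. First, let $w\geq0$ solve the first equation in \eqref{eq:wV}, with $0\in\partial\{w>0\}$ and $g$ comparable to $|x|^\kappa$, $\kappa\in\{0,2\}$. The Harnack inequality and the nondegeneracy argument of \cite{Caf} give
\begin{equation}\label{eq:growth}
w+|x||Dw|\leq C|x|^{2+\kappa},\qquad\fint_{B_s}w\geq cs^{2+\kappa}.
\end{equation}
Second, for $f\in C^2(B_1)$ and $\gamma\in(0,1)$ one has the pointwise estimate \cite{CZ}
\begin{equation}\label{eq:CZ}
|Df(0)|+\sup_{s\leq1/2}s^{-\gamma}|Df-Df(0)|_s\leq C_{n,\gamma}\Big(|f|_1+\sup_{s\leq1}|\Delta f|_s\Big).
\end{equation}

\subsection{Differences of solutions}
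Let $u_1,u_2$ be continuous solutions with values in a fixed compact set. Put
$$
\psi:=u_1-u_2,\quad\vt:=V_1-V_2,\quad\zeta:=w_1-w_2,\quad a:=|Du_1|+|Du_2|,
$$
and $b:=a|D\psi|+a^2|\psi|$. Then
\begin{equation}\label{eq:diff}
\begin{gathered}
\Delta|\psi|^2\geq2|D\psi|^2-Ca^2|\psi|^2,\qquad|\Delta\vt|\leq Cb,\qquad\Delta\zeta^\pm\geq-Cb,\\
|\vt|+|\zeta|\leq C|\psi|,\qquad|D\psi|+a|\psi|\approx|D\vt|+|D\zeta|+a|\psi|.
\end{gathered}
\end{equation}
Indeed, on $\Lambda_1$ we have $0\leq\rho(u_2)\leq-\nu_1\cdot\psi+C|\psi|^2$. This and the symmetric inequality on $\Lambda_2$ give
\begin{equation}\label{eq:mono}
\psi\cdot\Delta\psi\geq-Ca^2|\psi|^2,
\end{equation}
which is the first bound. The second follows from \eqref{eq:wV}. For the third, write $\chi_i=\chi_{\{w_i>0\}}$ and apply Kato's inequality to $\Delta\zeta=g_1(\chi_1-\chi_2)+(g_1-g_2)\chi_2$, where the first term has the sign of $\zeta$. The last line holds because $u$ and $(V,w)$ are smooth functions of each other.

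The inequalities \eqref{eq:diff} are invariant under dilations. If they hold in $B_2$ with $a$ bounded, the first one yields
\begin{equation}\label{eq:cacc}
\sup_{B_{7/4}}|\psi|+\sup_{s\leq3/2}s|D\psi|_s\leq C|\psi|_2.
\end{equation}

\subsection{Four types of singular points}
For constant $g$, the next lemma is due to Caffarelli \cite{Caf} and, as regards the rate, to Figalli and Serra \cite{FS}. Appendix \ref{app:rate} gives a proof for Lipschitz $g$.

\begin{lem}\label{lem:rate}
Let $0$ be a singular point with $g(0)>0$. Then $w=p+o(|x|^2)$, where $p\geq0$ is a quadratic form with $\Delta p=g(0)$. If $p$ has rank one, then $w=p+O(|x|^{2+2\alpha})$ for some $\alpha>0$.
\end{lem}

Let $\e_n>0$ be the dimensional constant of Proposition \ref{prop:scalar} below, and set
$$
T_{\rm I}:=\{x_{n-1}^2+x_n^2\leq\e_n^2|x|^2\}.
$$
If $x_0$ is a singular point of $u$, there are an orthogonal matrix $O$ and an integer $j\geq4$ with the following property. In the \emph{normalized coordinates} $x\mapsto x_0+Ox$ we have $B_{2/j}\subset\Omega$, $\|u\|_{C^{1,1}(B_{1/j})}\leq j$, and one of these alternatives holds in $B_{1/j}$:
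\begin{enumerate}[(I)]
\item $g(0)\geq1/j$ and $\Lambda\subset T_{\rm I}$;
\item $g(0)\geq1/j$ and $|w-\frac12g(0)x_n^2|\leq j|x|^{2+2\alpha}$, with $\alpha=1/j$;
\item $Du(0)=0$ and $D^2V(0)e_n=0$;
\item $Du(0)=0$ and $g\geq|x|^2/j$.
\end{enumerate}
For $g(x_0)>0$ this follows from Lemma \ref{lem:rate}. For $g(x_0)=0$ it follows from \eqref{eq:g} and $Dw(x_0)=0$.

In types I and IV we can take $O$ in a fixed countable dense set. The \emph{marking} is then $\pp:=x_0$, and $d:=n$. In types II and III only $\xi=Oe_n$ matters. We cover the sphere by finitely many closed coordinate balls, and choose $O$ as a smooth function of $\xi$ on each of them. The marking is then $\pp:=(x_0,\xi)$, and $d:=2n-1$. In all cases we view $\pp$ as a point of a bounded subset of $\R^d$.

A \emph{class} $\cS$ is the set of all pairs $(u,\pp)$ as above with a given type, a given $j$, and a given $O$ or coordinate ball. There are countably many classes.

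\section{Jacobi fields}\label{sec:jacobi}

Fix a continuous constraint map $u$. For an open set $U\subset\Omega$ let
$$
\cH(U):=\{\psi\in H^1(U;\R^m):\nu\cdot\psi\text{ vanishes on }\Lambda\},\qquad\cH_0(U):=\cH(U)\cap H^1_0,
$$
and
$$
Q(\psi,\eta):=\int D\psi:D\eta-\mu\,\nabla^2\rho_u(\psi,\eta).
$$
A \emph{Jacobi field} in $U$ is a $\psi\in\cH(U)$ with $Q(\psi,\eta)=0$ for all $\eta\in\cH_0(U)$. It is harmonic off $\Lambda$. We denote by $\cJ$ the space of Jacobi fields in $\Omega$ with smooth boundary values, and by $\cK\subset\cJ$ those with zero boundary values.

\subsection{Linearization}
Solutions of obstacle problems are in general only conically differentiable with respect to the data \cite{Mig}. We get around this by building Mosco convergence \cite{Mos} into the topology.

Let $P_u$ be the orthogonal projection of $H^1(\Omega)$ onto the functions vanishing on $\Lambda$. We topologize each class $\cS$ by the embedding
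$$
(u,\pp)\mapsto(u,\pp,P_u)\in C^1(\overline\Omega;\R^m)\times\R^d\times\{P:\|P\|\leq1\},
$$
where the last factor carries the strong operator topology. All three factors are separable and metrizable, so \emph{$\cS$ is metrizable and second countable}. If $P_{u_l}\to P_u$ strongly, then
\begin{equation}\label{eq:mosco}
f_l\rightharpoonup f\text{ in }H^1(\Omega),\ \ f_l\text{ vanishes on }\Lambda_l\quad\Longrightarrow\quad f\text{ vanishes on }\Lambda,
\end{equation}
because $(f_l,\eta)=(f_l,P_{u_l}\eta)\to(f,P_u\eta)$ for every $\eta$.

\begin{lem}\label{lem:lin}
Let $(u_l,\pp_l)$ and $(u_l',\pp_l')$ converge to $(u,\pp)$ in $\cS$. Suppose that $\psi_l:=c_l(u_l-u_l')\rightharpoonup\psi$ in $H^1(\Omega)$, where $c_l>0$. Then $\psi$ is a Jacobi field in $\Omega$.
\end{lem}

\begin{proof}
We have $c_l(w_l-w_l')\rightharpoonup\nu\cdot\psi$ in $H^1$. The positive part of $w_l-w_l'$ vanishes on $\Lambda_l$, and the negative part on $\Lambda_l'$. So $\psi\in\cH(\Omega)$ by \eqref{eq:mosco}.

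It suffices to test with those $\eta\in\cH_0(\Omega)$ for which $\nu\cdot\eta=0$ near $\Lambda$, as they are dense. Put $\eta_l:=\eta+((\nu-\nu_l)\cdot\eta)\nu_l$. Then $\eta_l\to\eta$ in $H^1$, and $\nu_l\cdot\eta_l=\nu\cdot\eta$ vanishes on $\Lambda_l\cup\Lambda_l'$ for large $l$. Hence
$$
\int D\psi_l:D\eta_l=c_l\int(\mu_l\nu_l-\mu_l'\nu_l')\cdot\eta_l=\int\mu_l'\,c_l(\nu_l-\nu_l')\cdot\eta_l.
$$
Now $c_l(\nu_l-\nu_l')\to\nabla^2\rho_u\psi$ in $L^2$, and $\mu_l'=-\nu_l'\cdot\Delta u_l'\to\mu$ weakly$^*$ in $L^\infty$. In the limit $Q(\psi,\eta)=0$.
\end{proof}

\begin{lem}\label{lem:ucp}
A Jacobi field $\psi$ in $U$ satisfies \eqref{eq:diff} with $\vt:=\nabla\Pi_u\psi$, $\zeta:=\nu\cdot\psi$ and $a:=|Du|$. If $U$ is connected, $U\setminus\Lambda\neq\emptyset$, and $\psi=0$ in $U\setminus\Lambda$, then $\psi=0$ in $U$.
\end{lem}

\begin{proof}
Testing with $\psi$ times a cutoff gives the first inequality. The matrix $A=\nabla\Pi_u$ is symmetric and $A\nu=0$, so we may test with $A\eta$ for any $\eta\in C_c^\infty$. This gives
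$$
\Delta\vt=-\mu A\nabla^2\rho_u\psi+2D_iA\,D_i\psi+(\Delta A)\psi,
$$
which is bounded by $Cb$. The function $\zeta$ vanishes on $\Lambda$, and $|\Delta\zeta|\leq Cb$ off $\Lambda$ because $\psi$ is harmonic there. Hence $\Delta\zeta^\pm\geq-Cb$ in $U$. The last line of \eqref{eq:diff} is clear.

Under the additional assumptions $\psi=\vt$ a.e., since on $\Lambda$ the matrix $A$ is the projection onto $\nu^\perp$. Thus $|\Delta\psi|\leq C(|\psi|+|D\psi|)$, and $\psi$ vanishes on an open set. By unique continuation \cite{Aro}, $\psi=0$.
\end{proof}

The form $Q$ is a compact perturbation of the Dirichlet form, so $\cK$ is finite-dimensional. The normal derivative $\dn:\cK\to C^\infty(\partial\Omega;\R^m)$ is injective: a field with zero Cauchy data vanishes in $\Omega\setminus\Lambda$, hence in $\Omega$.

Let $f\in L^2$ have compact support in $\Omega$, and let $\vp$ be smooth. By the Fredholm alternative, the problem
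\begin{equation}\label{eq:bvp}
\psi\in\cH(\Omega),\qquad\psi|_{\partial\Omega}=\vp,\qquad Q(\psi,\eta)=\int f\cdot\eta\quad\forall\eta\in\cH_0(\Omega)
\end{equation}
is solvable if and only if $\int f\cdot\eta=\int_{\partial\Omega}\vp\cdot\dn\eta$ for all $\eta\in\cK$. So for every $f$ it is solvable with some $\vp$. Also, if $F\supset\dn\cK$ is a finite-dimensional space of smooth data, then
\begin{equation}\label{eq:index}
\cJ_F:=\{\psi\in\cJ:\psi|_{\partial\Omega}\in F\}\quad\text{has dimension }\dim F.
\end{equation}

\subsection{Runge approximation}
A \emph{pocket} of a ball $B\Subset\Omega$ is a component of $\Omega\setminus(\Lambda\cup\overline B)$ that does not reach $\partial\Omega$. The proof of the next lemma uses the classical duality argument of Lax and Malgrange.

\begin{lem}\label{lem:runge}
Let $0\in\Lambda$.
\begin{enumerate}[(i)]
\item Let $B\subset B'\Subset B''\Subset\Omega$ be balls centered at $0$, and assume that all pockets of $B$ lie in $B'$. Then every Jacobi field in $B''$ is a limit in $L^2(B)$ of elements of $\cJ$.
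\item Let $\|\cdot\|_\circ$ be a seminorm on germs of Jacobi fields at $0$. Assume that, for each small $s$, $\|\psi\|_\circ\leq C_s|\psi|_s$ for all Jacobi fields in $B_s$. Then $\cJ$ is dense in the space of germs for this seminorm.
\end{enumerate}
\end{lem}

\begin{proof}
Let $f\in L^2(B)$ be orthogonal to $\cJ$. As $f\perp\cK$, problem \eqref{eq:bvp} has a solution $\Phi$ with $\vp=0$. Adding an element of $\cK$, we arrange that $\dn\Phi\perp\dn\cK$. Then $\dn\Phi$ is the trace of some element of $\cJ$. Inserting that element in Green's formula
$$
Q(\Phi,\psi)=\int f\cdot\psi+\int_{\partial\Omega}\psi\cdot\dn\Phi,\qquad\psi\in\cH(\Omega),
$$
we find $\dn\Phi=0$. Thus $\Phi$ vanishes in all components of $\Omega\setminus(\Lambda\cup\overline B)$ other than pockets, and $Q(\Phi,\psi)=\int f\cdot\psi$ for all $\psi\in\cH(\Omega)$.

(i) By Lemma \ref{lem:ucp}, $\Phi=0$ in $\Omega\setminus\overline{B'}$, so $\Phi\in\cH_0(B'')$. For a Jacobi field $\psi$ in $B''$ we get $\int f\cdot\psi=Q(\Phi,\psi)=0$. This proves the density.

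(ii) Let $\ell$ be a linear functional on germs, bounded by $\|\cdot\|_\circ$ and zero on $\cJ$. By the Hahn--Banach theorem it suffices to show that $\ell=0$. For each small $s$, $\ell$ is represented on Jacobi fields in $B_s$ by some $f_s\in L^2(B_s)$. Let $\Phi_s$ be the corresponding field.

Take $f\in C_c^\infty(\Omega\setminus(\Lambda\cup\overline B_s))$, and let $\psi$ solve \eqref{eq:bvp} with this $f$ and some $\vp$. Then $\psi$ is a Jacobi field in $B_s$, and for all $s'\leq s$
$$
\int f\cdot\Phi_{s'}=Q(\psi,\Phi_{s'})=\int f_{s'}\cdot\psi=\ell(\psi).
$$
Each point of $\Omega\setminus\Lambda$ is joined to $\partial\Omega$ by a path avoiding $\Lambda$, and $0\in\Lambda$. By compactness, the support of $f$ meets no pocket of $B_{s'}$ once $s'$ is small. The left-hand side is then zero, so it is zero for $s'=s$ too. Hence $\Phi_s=0$ in $\Omega\setminus(\Lambda\cup\overline B_s)$. As in (i), $\ell$ vanishes on Jacobi fields in $B_{2s}$. Since $s$ is arbitrarily small, $\ell=0$.
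\end{proof}

\section{Estimates for the distance part}\label{sec:scalar}

This section concerns scalar functions only.

\subsection{Points with positive right-hand side}
Fix $R\geq16$. We treat two cases together:
\begin{enumerate}[(I)]
\item $\alpha=0$ and $T=T_{\rm I}$;
\item $\alpha\in(0,\frac14]$ and $T=\{|x_n|\leq\e|x|^{1+\alpha}\}$.
\end{enumerate}
For a compact set $E\subset T\cap\overline B_R$, let $\cX(E)$ be the space of all $h\in H^1_{loc}(\R^n)$ that vanish on $E$, are harmonic off $E$, and satisfy $h=q+O(|x|)$ at infinity. Here $q=0$ in case I, and $q$ is any element of $\Span\{x_ix_n:i<n\}$ in case II. Then
\begin{equation}\label{eq:dimX}
\dim\cX(E)\geq n+1\ \text{ in case I},\qquad\dim\cX(E)\geq2n\ \text{ in case II}.
\end{equation}
Indeed, from $q$ plus any linear function we can subtract a bounded solution of the exterior Dirichlet problem with the same values on $E$. For one more element, take the harmonic functions in $B_l\setminus E$ that vanish on $E$, are constant on $\partial B_l$, and have mean one on $\partial B_{2R}$. By Harnack's inequality they subconverge as $l\to\infty$. The limit is nonzero and nonnegative, hence $O(\log|x|)$.

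\begin{prop}\label{prop:scalar}
There are $\e_n=\e_n(n)>0$ in case I, and $\e=\e(n,\alpha,R)>0$ in case II, such that the following holds. Let $v\in C^{1,1}(B_1)$ satisfy $v=O(|x|^{2+\alpha})$ and
$$
\Delta v=\sigma+e,\qquad v\sigma\geq0,\qquad\sigma=0\text{ outside }T.
$$
Then, for every compact $E\subset T\cap\overline B_R$ and every $h\in\cX(E)$,
\begin{equation}\label{eq:scalar}
|h|_{4R}+\sup_{s\leq1/2}|Dv|_s\leq C\Big(|v-h|_1+\sup_{s\leq1}s^{-1/2}|e|_s\Big),
\end{equation}
where $C$ depends only on $n$, $\alpha$ and $R$.
\end{prop}

The constant in $O(|x|^{2+\alpha})$ does not enter the estimate. For $h=0$, \eqref{eq:scalar} is an a priori bound. For general $h$ it says that $v$ stays away from the nonzero elements of $\cX(E)$.

We work on the cylinder $Z=\R\times\mathbb S^{n-1}$, with $x=e^t\theta$. If $z=|x|^\lambda\phi$, then $|x|^{2-\lambda}\Delta z=L\phi$, where
$$
L\phi:=\phi_{tt}+(2\lambda+n-2)\phi_t+\Delta_\theta\phi+\lambda(\lambda+n-2)\phi.
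$$
On $Z$, $D$ denotes the full gradient and $\|\cdot\|$ the $L^2$ norm. Let $S_+=\{\theta_n>0\}$ and $Z_+=\R\times S_+$. Let $\mathsf P$ be the orthogonal projection of $L^2(S_+)$ onto $\Span\{\theta_i\theta_n:i<n\}$, applied for each $t$. The next lemma is proved in Appendix \ref{app:half}.

\begin{lem}\label{lem:half}
Let $\lambda=2$. There are $c_n\in(0,1)$ and $C_n$ such that, for all $\phi\in H^1(Z_+)$,
$$
c_n\int_{Z_+}\phi_t^2\leq\int_{Z_+}\big(|D\phi|^2-2n\phi^2\big)+2\langle L\phi,\mathsf P\phi\rangle+C_n\|L\phi\|^2_{H^{-1}(Z_+)}.
$$
Here $H^{-1}$ is the dual of $H^1_0$; note that $\mathsf P\phi\in H^1_0(Z_+)$.
\end{lem}

\begin{proof}[Proof of Proposition \ref{prop:scalar}]
Let $\lambda=3/2$ in case I and $\lambda=2$ in case II. Denote by $\delta$ the bracket in \eqref{eq:scalar}, which we may assume finite, and set
$$
N^2:=\delta^2+|h|_{4R}^2+\int_{B_1}|x|^{\alpha-n-2\lambda}v^2<\infty.
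$$
For smooth $\eta\geq0$ with compact support, in $B_1$ and in $\R^n$ respectively,
\begin{equation}\label{eq:energy}
\int\eta|Dv|^2\leq\frac12\int v^2\Delta\eta+\int\eta|ev|,\qquad\int\eta|Dh|^2=\frac12\int h^2\Delta\eta.
\end{equation}
So $v$ and $h$ satisfy Caccioppoli inequalities, and $h^2$ is subharmonic. Since $|v|_s\leq CNs^{3/2}$, it is enough to prove that $N\leq C\delta$.

\smallskip
\emph{Step 1: Gluing.} Let $\chi\in C_c^\infty(B_{1/2};[0,1])$ equal one on $B_{1/4}$, and let $A=B_{1/2}\setminus B_{1/4}$. Put
$$
z:=\chi v+(1-\chi)h,\qquad\phi:=|x|^{-\lambda}z,\qquad[\eta]^2:=\int_{\{t<\log3R\}}e^{\alpha t}(\eta^2+|D\eta|^2).
$$
By Caccioppoli's inequality on dyadic annuli, $\phi$ is of class $H^1$ near $t=-\infty$, and
$$
[\phi]+\|v\|_{H^1(A)}+\|h\|_{H^1(A)}\leq CN.
$$
Outside $T\cap\overline B_R$ we have $\Delta z=\chi e+2D\chi\cdot D(v-h)+(v-h)\Delta\chi$. Therefore
\begin{equation}\label{eq:off}
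|\langle L\phi,\eta\rangle|\leq C\delta[\eta]\quad\text{if }\eta\in H^1(Z)\text{ vanishes near }T\cap\overline B_R.
\end{equation}
The distribution $L\phi$ is supported in $\{t\leq\log R\}$, and we claim that
\begin{equation}\label{eq:sign}
-\langle L\phi,\phi\rangle\leq C\delta N.
\end{equation}
Let $\omega$ be $|x|^{2-n-2\lambda}$ times a cutoff equal to one on $B_{2R}$. The left-hand side equals $\int\omega|Dz|^2-\frac12z^2\Delta\omega$. By convexity,
$$
|Dz|^2\leq\chi|Dv|^2+(1-\chi)|Dh|^2+C|v-h|\big(|Dv|+|Dh|+|v-h|\big)\chi_A.
$$
We use \eqref{eq:energy} with $\eta=\chi\omega$ for $v$, as the decay at the origin allows, and with $\eta=(1-\chi)\omega$ for $h$. Since $\int\chi\omega|ev|\leq C\delta N$, we get
$$
-\langle L\phi,\phi\rangle\leq\frac12\int(v^2-z^2)\Delta(\chi\omega)+(h^2-z^2)\Delta((1-\chi)\omega)+C\delta N.
$$
The integrand is supported in $A$ and bounded by $C|v-h|(|v|+|h|)$. This proves \eqref{eq:sign}.

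\smallskip
\emph{Step 2: Case I.} Here $\phi\in H^1(Z)$, and \eqref{eq:sign} gives $\|\phi\|_{H^1}^2\leq C_n\|\phi\|^2+C\delta N$. On $e^{i\tau t}$ times a spherical harmonic of degree $l$, the operator $L$ is multiplication by
$$
(\tfrac32-l+i\tau)(l+n-\tfrac12+i\tau),
$$
whose modulus is at least $c_n(1+l^2+\tau^2)$. So there is $\eta$ with $L^*\eta=\phi$ and $\|\eta\|_{H^2}\leq C_n\|\phi\|$.

Let $\chi_*$ be the logarithmic cutoff in $|(\theta_{n-1},\theta_n)|$ that equals one below $2\e_n$ and zero above $\sqrt{\e_n}$. (For $n=2$, $\chi_*=0$.) The embedding $H^2\subset L^\infty\cap W^{1,4}$, on the two-dimensional discs normal to $\{\theta_{n-1}=\theta_n=0\}$, gives $\|\chi_*\eta\|_{H^1}\leq C_n|\log\e_n|^{-1/2}\|\eta\|_{H^2}$. By \eqref{eq:off},
$$
\|\phi\|^2=\langle L\phi,\chi_*\eta\rangle+\langle L\phi,(1-\chi_*)\eta\rangle\leq\big(C_n|\log\e_n|^{-1/2}\|\phi\|_{H^1}+C\delta\big)\|\phi\|.
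$$
For a small dimensional $\e_n$ we obtain $\|\phi\|^2\leq C\delta N$. Since $h^2$ is subharmonic, $|h|_{4R}\leq C\|\phi\|$. Since $v=z$ in $B_{1/4}$ and $|v|_1\leq|h|_1+\delta$, it follows that $N\leq C(\|\phi\|+\delta)$. Hence $N\leq C\delta$.

\smallskip
\emph{Step 3: Case II, the main inequality.} We show that
\begin{equation}\label{eq:key}
\|\phi_t\|^2+|q|^2\leq C(\delta+\e N)N,\qquad\text{where }|q|^2:=\int_{\mathbb S^{n-1}}q^2.
\end{equation}
As $t\to+\infty$, $\phi-q$ decays exponentially with its derivatives. Let $\beta$ be smooth, equal to one on $(-\infty,1]$ and zero on $[2,\infty)$. For large $l$ put $\phi_l:=\beta(t/l)\phi\in H^1(Z)$. Then $L\phi_l=L\phi+F_l$, where $F_l$ is supported in $\{l\leq t\leq2l\}$ and
$$
F_l=(n+2)l^{-1}\beta'(t/l)q+O(l^{-2}).
$$
Let $\mathsf P$ act on each hemisphere, so that $\mathsf Pq=q$. As $l\to\infty$,
\begin{equation}\label{eq:far}
\|F_l\|\to0,\qquad\langle F_l,\phi_l\rangle\to-\tfrac{n+2}2|q|^2,\qquad\langle F_l,\mathsf P\phi_l\rangle\to-\tfrac{n+2}2|q|^2.
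\end{equation}

Next we remove a thin layer containing $T\cap\overline B_R$. Choose a smooth $\iota(t)\geq0$, equal to $2\e e^{\alpha t}$ for $t\leq\log2R$ and zero for $t\geq\log3R$, with $\iota+|\iota'|\leq C\e e^{\alpha t}$. The maps
$$
\Xi_\pm(t,\theta):=\Big(t,\frac{\theta\pm\iota(t)e_n}{|\theta\pm\iota(t)e_n|}\Big)
$$
send the half-cylinders $Z_\pm$ onto the two sides of the layer $\Sigma=\{|\theta_n|\leq\iota/\sqrt{1+\iota^2}\}$. They differ from the identity by $O(\e e^{\alpha t})$ in $C^1$, and only for $t<\log3R$. Put $\phi^\pm:=\phi_l\circ\Xi_\pm$. A change of variables in the weak form of $L$, together with \eqref{eq:off}, gives
\begin{equation}\label{eq:flat}
|\langle L\phi^\pm-F_l,\eta\rangle|\leq C(\delta+\e N)[\eta]\qquad\forall\eta\in H^1_0(Z_\pm).
\end{equation}
The same change of variables alters the integrals of $\phi_l^2$, $(\partial_t\phi_l)^2$ and $|D\phi_l|^2$ by at most $C\e N^2$. Moreover $\int_\Sigma\phi^2\leq C\e N^2$, by the one-dimensional Sobolev inequality across the layer.

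Apply Lemma \ref{lem:half} to $\phi^+$ and to the reflection of $\phi^-$. Add the two inequalities to
$$
c_n\int_\Sigma\phi_t^2\leq\int_\Sigma(|D\phi|^2-2n\phi^2)+C\e N^2.
$$
Using \eqref{eq:flat} and $[\mathsf P\phi^\pm]\leq CN$, we obtain
$$
c_n\|\partial_t\phi_l\|^2\leq\int_Z(|D\phi_l|^2-2n\phi_l^2)+2\langle F_l,\mathsf P\phi_l\rangle+C\|F_l\|^2+C(\delta+\e N)N.
$$
The integral equals $-\langle L\phi_l,\phi_l\rangle=-\langle L\phi,\phi\rangle-\langle F_l,\phi_l\rangle$. By \eqref{eq:sign} and \eqref{eq:far}, in the limit
$$
c_n\|\phi_t\|^2\leq\tfrac{n+2}2|q|^2-(n+2)|q|^2+C(\delta+\e N)N,
$$
which is \eqref{eq:key}.

\smallskip
\emph{Step 4: Case II, conclusion.} In $\{|x|>R\}$ the function $f=x\cdot Dh-2h=|x|^2\phi_t$ is harmonic and $O(|x|)$. Its norm in $L^2(B_{3R}\setminus B_R)$ is at most $C\|\phi_t\|$. This controls the components of $f$ along spherical harmonics of degree zero and one. The rest of $f$ decays at infinity, and is controlled by the maximum principle. Hence $|f|\leq C\|\phi_t\||x|$ for $|x|\geq2R$. Integrating $\phi_t$ from $t=+\infty$, we get $|\phi-q|\leq C\|\phi_t\|$ for $t\geq\log2R$.

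By subharmonicity of $h^2$, this gives $|h|_{4R}\leq C(\|\phi_t\|+|q|)$. Integrating $\phi_t$ backwards from $t=\log2R$, and using $\alpha>0$, we also get
$$
\int_{\{t<0\}}e^{\alpha t}\phi^2\leq C(\|\phi_t\|+|q|)^2.
$$
So $N\leq C(\|\phi_t\|+|q|+\delta)$. Now \eqref{eq:key} gives $N^2\leq C\delta N+C\e N^2$, with $C$ independent of $\e$. For small $\e$ we conclude that $N\leq C\delta$.
\end{proof}

\subsection{Points with degenerate right-hand side}

\begin{prop}\label{prop:degenerate}
For $i=1,2$, let $w_i\geq0$ solve $\Delta w_i=g_i\chi_{\{w_i>0\}}$ in $B_{2R}$, with $0\in\partial\{w_i>0\}$ and $K^{-1}|x|^2\leq g_i\leq K|x|^2$. Let $U=B_R\cap\{w_2>0\}$, and let $h$ be harmonic in $U$ with $h-w_2\in H^1_0(U)$. There are $\gamma\in(0,1)$ and $C$, depending only on $n$, $K$ and $R$, such that
$$
\beta\leq C\Big(|w_1-w_2-\beta h|_1+\sup_{s\leq1}s^{-1-\gamma}|g_1-g_2|_s\Big)\qquad\forall\beta\geq0.
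$$
\end{prop}

\begin{proof}
Fix a small $s_0>0$. Let $G\in H^1_0(U)$ solve $-\Delta G=c_0\chi_{B_{s_0}}$ in $U$, with $c_0>0$ chosen so that $\int G|x|^2=1$. Extended by zero, $G$ is nonnegative and $-\Delta G\leq c_0\chi_{B_{s_0}}$ in $\R^n$.

For $2s_0\leq s\leq1$, let $\eta_s$ be a standard cutoff between $B_{s/2}$ and $B_s$, and define
$$
J_s(f):=\int DG\cdot D(\eta_sf)-D(\eta_sG)\cdot Df.
$$
Integrating by parts,
\begin{equation}\label{eq:J}
J_s(f)=-\int G\,(2D\eta_s\cdot Df+f\Delta\eta_s)=\int f\,(2DG\cdot D\eta_s+G\Delta\eta_s).
\end{equation}
On the other hand, the equations give
\begin{gather*}
J_s(w_2)=c_0\int_{B_{s_0}}w_2+\int\eta_sGg_2,\qquad J_s(w_1)\leq c_0\int_{B_{s_0}}w_1+\int\eta_sGg_1,\\
J_s(h)=c_0\int_{B_{s_0}}h\geq c_0\int_{B_{s_0}}(h-w_2)=\int Gg_2\geq K^{-1}.
\end{gather*}
The first of these, with \eqref{eq:J} and \eqref{eq:growth}, yields
$$
c_0\int_{B_{s_0}}w_2+\int_{B_{s/2}}G|x|^2\leq C\int_{B_s\setminus B_{s/2}}G|x|^2.
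$$
By hole filling, there is $\gamma_0\in(0,1)$ with $\int_{B_s}G|x|^2\leq Cs^{\gamma_0}$ for all $s\geq s_0$. Hence $c_0\int_{B_{s_0}}w_2\leq Cs_0^{\gamma_0}$, and by \eqref{eq:growth} the same holds for $w_1$.

As $G$ is subharmonic outside $\overline B_{s_0}$, we have $G\leq C|x|^{\gamma_0-n-2}$ for $2s_0\leq|x|\leq1$. Also $|J_1(f)|\leq C|f|_1$, by \eqref{eq:J} and Caccioppoli's inequality. Therefore
\begin{align*}
K^{-1}\beta&\leq J_1(\beta h-w_1+w_2)+J_1(w_1)-J_1(w_2)\\
&\leq C|w_1-w_2-\beta h|_1+Cs_0^{\gamma_0}+C\int_{B_1}|x|^{\gamma_0-n-2}|g_1-g_2|.
\end{align*}
Take $\gamma=1-\gamma_0/2$, sum over dyadic annuli, and let $s_0\to0$.
\end{proof}

\section{Transversality at singular points}\label{sec:trans}

Fix a class $\cS$ and an element $(u,\pp)\in\cS$.

\begin{defn}
A Jacobi field $\psi$ in $\Omega$ is \emph{tangent} if it is a limit as in Lemma \ref{lem:lin}, with the additional property $c_l|\pp_l-\pp_l'|\to0$.
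\end{defn}

The zero field is tangent, and if $\psi$ is tangent then so is $-\psi$.

\begin{prop}\label{prop:trans}
There is a subspace $Y\subset\cJ$ of dimension $d+1$ that contains no nonzero tangent field.
\end{prop}

In the proof each map is written in its own normalized coordinates. Since $c_l|\pp_l-\pp_l'|\to0$, the differences of $u$, $V$ and $w$, multiplied by $c_l$, still converge in $L^2$ near the origin to $\psi$, $\vt=\nabla\Pi_u\psi$ and $\zeta=\nu\cdot\psi$. So homogeneous $L^2$ estimates for differences of elements of $\cS$ pass to tangent fields.

To work \emph{at scale $r$} means to replace $u$ by $u(r\,\cdot)$ and $\psi$ by $\psi(r\,\cdot)$, keeping all the names. This preserves \eqref{eq:main} and the notion of Jacobi field. In $B_{2R}$ we then have $|Du|\leq Cr$ and $|D^2u|\leq Cr^2$. In types III and IV we also have $|Du|\leq Cr^2|x|$. Constants depend on $M$, $\cS$ and $R$, but never on $r$.

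\subsection{Construction of Jacobi fields}
In type III we take $R=16$. In the other types $R$ is given by the next lemma.

\begin{lem}\label{lem:pocket}
In types I, II and IV there is $R\geq16$ such that, for small $r$, all pockets of $B_{2r}$ lie in $B_{Rr/2}$.
\end{lem}

\begin{proof}
Near the origin $g$ is comparable to $|x|^\kappa$, with $\kappa\in\{0,2\}$. Let $U$ be a pocket, so that $\partial U\subset\Lambda\cup\partial B_{2r}$. By the maximum principle and \eqref{eq:growth}, $\partial U$ meets $\partial B_{2r}$ and $\sup_Uw\leq Cr^{2+\kappa}$.

If $U\not\subset B_{Rr/2}$, there is $y\in U$ with $|y|=Rr/2$. For a small $c>0$, the function $w-c(Rr)^\kappa|x-y|^2$ is subharmonic in $U\cap B_{Rr/4}(y)$, positive at $y$, and negative on $\Lambda$. Hence $\sup_Uw\geq c(Rr)^{2+\kappa}/16$. As $c$ and $C$ do not depend on $R$, this is impossible for large $R$.
\end{proof}

Fix a unit vector $\mathbf t\perp\nu(0)$.

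\begin{lem}\label{lem:local}
Work at a small scale $r$. Let $h\in H^1(B_R)$ vanish on $\Lambda$ and be harmonic off $\Lambda$, and let $q$ be a harmonic polynomial. There is a Jacobi field $\psi$ in $B_R$ such that
\begin{equation}\label{eq:local}
|\psi-h\nu-q\mathbf t|_2\leq Cr\big(\|h\|_{H^1(B_R)}+\|q\|_{H^1(B_R)}\big).
\end{equation}
In types I, II and IV one can take $\psi\in\cJ$. On any finite-dimensional space of pairs $(h,q)$, the field $\psi$ can be chosen to depend linearly on $(h,q)$.
\end{lem}

\begin{proof}
Let $I$ be the bracket in \eqref{eq:local}. The field $\hat\psi=h\nu+q\nabla\Pi_u\mathbf t$ lies in $\cH(B_R)$, and it is within $CrI$ of $h\nu+q\mathbf t$ in $H^1$. For $\eta\in\cH_0(B_R)$,
$$
Q(\hat\psi,\eta)=\int Dh\cdot D(\nu\cdot\eta)+Dq\cdot D(\mathbf t\cdot\eta)+O(rI\|\eta\|_{H^1}),
$$
and the integral vanishes. Since $\mu\leq Cr^2$, the form $Q$ is uniformly coercive on $\cH_0(B_R)$. So the Jacobi field with the boundary values of $\hat\psi$ satisfies \eqref{eq:local}. For the remaining claims, apply Lemmas \ref{lem:runge}(i) and \ref{lem:pocket} to the elements of a basis.
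\end{proof}

In each type we shall construct a linear map from a space of dimension $d+1$ into $\cJ$ that sends only the zero vector to a tangent field. Such a map is injective, and its image is the space $Y$ of Proposition \ref{prop:trans}.

\subsection{Types I and II}
Work at a small scale $r$. For every element of $\cS$ we have $\Lambda\cap\overline B_R\subset T$, with $T$ as in Proposition \ref{prop:scalar}. In type II this is because $|x_n|\leq2jr^\alpha|x|^{1+\alpha}$ on $\Lambda$. Let $E=\Lambda\cap\overline B_R$ for the fixed map $u$. We claim that the difference of any two elements of $\cS$ satisfies
\begin{equation}\label{eq:cone}
|h|_{4R}\leq C|\zeta-h|_1+Cr|\psi|_2\qquad\forall h\in\cX(E).
\end{equation}

Let $K:=|\psi|_2+\sup_{s\leq1}|D\psi|_s$, which is finite. By \eqref{eq:diff} and \eqref{eq:cacc}, $|\Delta\vt|_s\leq CrK$ for $s\leq1$. So \eqref{eq:CZ} and \eqref{eq:cacc} give
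\begin{equation}\label{eq:theta}
|D\vt(0)|+s^{-1/2}|D\vt-D\vt(0)|_s\leq C(|\psi|_2+rK),\qquad s\leq1.
\end{equation}
By Poincar\'e's inequality on dyadic balls, $|\psi-\psi(0)|_s\leq CKs$. By \eqref{eq:g}, the function $f:=g_1-g_2$ has the form $A_1:D\vt+A_2\cdot\psi$, with $\|A_i\|_{C^{0,1}(B_1)}\leq Cr$. Therefore
$$
|f(0)|+s^{-1/2}|f-f(0)|_s\leq CrK,\qquad s\leq1.
$$

Put $\varkappa:=g_1(0)/g_2(0)$ and $v:=w_1-\varkappa w_2$. Then $v=O(|x|^{2+\alpha})$, with $\alpha=0$ in type I, and
$$
\Delta v=\sigma+e,\qquad\sigma=g_1(\chi_1-\chi_2),\qquad e=(g_1-\varkappa g_2)\chi_2.
$$
Clearly $v\sigma\geq0$, and $\sigma=0$ outside $T$. Since $g_2(0)\geq r^2/j$, we have $|1-\varkappa|\leq CK/r$. Moreover $|Dg_2|\leq Cr^3$ and $\|w_2\|_{C^1(B_1)}\leq Cr^2$. As $g_1-\varkappa g_2$ vanishes at the origin, we deduce that
$$
\sup_{s\leq1}s^{-1/2}|e|_s+\|v-\zeta\|_{C^1(B_1)}\leq CrK.
$$
Proposition \ref{prop:scalar} now gives
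\begin{equation}\label{eq:zeta}
|h|_{4R}+\sup_{s\leq1/2}|D\zeta|_s\leq C(|\zeta-h|_1+rK).
\end{equation}
Take first $h=0$. Together with \eqref{eq:theta}, \eqref{eq:diff} and \eqref{eq:cacc}, this yields $K\leq C(|\psi|_2+rK)$. So $K\leq C|\psi|_2$ for small $r$, and \eqref{eq:zeta} implies \eqref{eq:cone}.

Inequality \eqref{eq:cone} is homogeneous in $(\psi,\zeta,h)$, so it holds for tangent fields. By \eqref{eq:dimX}, $\cX(E)$ has a subspace of dimension $d+1$. For $h$ in it, Lemma \ref{lem:local} and Caccioppoli's inequality give $\psi^h\in\cJ$ with $|\psi^h-h\nu|_2\leq Cr|h|_{4R}$. If $\psi^h$ is tangent, \eqref{eq:cone} gives $|h|_{4R}\leq Cr|h|_{4R}$. For small $r$ this forces $h=0$. \qed

\subsection{Type III}
We need second derivatives of $\vt$ at the origin. They are borderline, since for $\zeta$ we only have a uniform bound in $L^\infty$.

\begin{lem}\label{lem:dini}
Suppose that \eqref{eq:diff} holds in $B_{2s}$, $s\leq1$, with $a\leq C|x|$. Then
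$$
\int_{B_s}|\Delta\vt|\,|x|^{-n}\leq C|\psi|_{2s}.
$$
\end{lem}

\begin{proof}
We have $|\Delta\vt|\leq C(|x||D\psi|+|x|^2|\psi|)$. In view of \eqref{eq:cacc}, it suffices to bound $\int_{B_s}|D\psi||x|^{1-n}$. This integral is scale invariant, so we may take $s=1$ and $|\psi|_2=1$. By \eqref{eq:cacc}, $|b|_{s'}\leq C$ for all $s'\leq3/2$.

Let $f$ be $\zeta^\pm$ or a component of $\vt$. Then $|f|\leq C$ and $\Delta f\geq-Cb$. If $G$ is the Green function of $B_{3/2}$ with pole at $0$, Green's formula gives $\int G\,d|\Delta f|\leq C$. Write $f$ as the Newtonian potential of the restriction of $\Delta f$ to $B_{5/4}$, plus a function harmonic in $B_{5/4}$. Since
$$
\int_{B_1}|x-y|^{1-n}|x|^{1-n}\,dx\leq CG(y)\qquad\text{for }y\in B_{5/4},
$$
we obtain $\int_{B_1}|Df||x|^{1-n}\leq C$. The last line of \eqref{eq:diff} finishes the proof.
\end{proof}

We work at the original scale, with a difference or a Jacobi field. For a homogeneous harmonic polynomial $q$ of degree $i\in\{1,2\}$, set
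$$
m_q(s):=s^{1-n-2i}\int_{\partial B_s}q\,\mathbf t\cdot\vt,\qquad\text{so that}\qquad m_q'(s)=s^{1-n-2i}\int_{B_s}q\,\mathbf t\cdot\Delta\vt.
$$
By Lemma \ref{lem:dini}, the limit $m_q(0)$ exists and
\begin{equation}\label{eq:jet}
|m_q(s)-m_q(0)|\leq Cs^{2-i}|q|\,|\psi|_{2s},
\end{equation}
where $|q|$ is the norm in $L^2(\partial B_1)$. Let $X_1$ be the space of linear functions, and let
$$
X_2:=\Span\{x_1x_n,\dots,x_{n-1}x_n,\ nx_n^2-|x|^2\},\qquad X:=X_1\oplus X_2.
$$
Then $\dim X=2n=d+1$. Define $\cT_i\psi\in X_i$ by $\int_{\partial B_1}q\,\cT_i\psi=m_q(0)$ for all $q\in X_i$. Put $\cT=\cT_1+\cT_2$ and $\|\psi\|_*:=\limsup_{s\to0}|\psi|_s$.

For a difference of two elements of $\cS$, the map $\vt$ is $C^2$, with $D\vt(0)=0$, $D^2\vt(0)e_n=0$ and, by \eqref{eq:wV}, $\Delta\vt(0)=0$. Hence $m_q(0)=0$ for $q\in X_i$, and \eqref{eq:jet} gives $|m_q(s)|\leq Cs^{2-i}|q||\psi|_{2s}$. This bound passes to tangent fields for a.e.\ $s$. Letting $s\to0$, we find
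\begin{equation}\label{eq:coneIII}
\cT_1\psi=0,\qquad|\cT_2\psi|\leq C\|\psi\|_*\qquad\text{for every tangent }\psi.
\end{equation}

Given $q\in X$, take the field of Lemma \ref{lem:local} with $h=0$, and return it to the original scale. By \eqref{eq:local}, \eqref{eq:cacc}, and \eqref{eq:jet} averaged over $s\in(r/2,r)$, it satisfies
$$
|(\cT\psi)(r\,\cdot)-q|\leq Cr|q|,\qquad\|\psi\|_*\leq C|q|.
$$
By \eqref{eq:jet} and \eqref{eq:cacc}, Lemma \ref{lem:runge}(ii) applies to the seminorm $|\cT\psi|+\|\psi\|_*$. So there are $\psi^q\in\cJ$, linear in $q$, with the same two bounds. If $\psi^q$ is tangent, \eqref{eq:coneIII} gives $|(\cT\psi^q)(r\,\cdot)|\leq Cr^2|q|$. Then $|q|\leq Cr|q|$, so $q=0$ for small $r$. \qed

\subsection{Type IV}
Work at a small scale $r$, and consider a difference of two elements of $\cS$. We have $D\vt(0)=0$. By \eqref{eq:diff} and \eqref{eq:cacc}, $|\Delta\vt|_s\leq Cr^2|\psi|_2$ for $s\leq1$. Applying \eqref{eq:CZ} to $\vt-q\mathbf t$, we get
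\begin{equation}\label{eq:coneIVa}
|q|\leq C|\vt-q\mathbf t|_1+Cr^2|\psi|_2\qquad\text{for every linear }q.
\end{equation}
Let $\gamma$ be the exponent of Proposition \ref{prop:degenerate} for the functions $r^{-4}w_i$; it does not depend on $r$. By \eqref{eq:CZ} and \eqref{eq:cacc}, $|D\vt|_s\leq Cs^\gamma|\psi|_2$ for $s\leq1$. By \eqref{eq:g}, $|g_1-g_2|\leq C(a|D\vt|+a^2|\psi|)$, so $|g_1-g_2|_s\leq Cr^2s^{1+\gamma}|\psi|_2$. The proposition gives
\begin{equation}\label{eq:pairIV}
\beta\leq C|\zeta-\beta h[u_2]|_1+Cr^2|\psi|_2\qquad\forall\beta\geq0,
\end{equation}
where $h[u_2]$ is the harmonic replacement of $r^{-4}w_2$ in $B_R\cap\{w_2>0\}$. Note that $\|h[u_2]\|_{H^1(B_R)}\leq C$.

Suppose that $(u_l,\pp_l)\to(u,\pp)$ in $\cS$. Any weak limit of $h[u_l]$ is harmonic in $B_R\cap\{w>0\}$ and equals $r^{-4}w$ on $\partial B_R$. It vanishes on $\Lambda$, by \eqref{eq:mosco} applied to $h[u_l]-r^{-4}w_l$. So $h[u_l]\to h:=h[u]$ in $L^2$. Thus \eqref{eq:coneIVa} and \eqref{eq:pairIV} pass to tangent fields. Using both $\psi$ and $-\psi$, we find that every tangent field satisfies
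$$
|\beta|+|q|\leq C\big(|\zeta-\beta h|_1+|\vt-q\mathbf t|_1+r^2|\psi|_2\big)
$$
for all $\beta\in\R$ and all linear $q$. The pairs $(\beta,q)$ form a space of dimension $n+1=d+1$. For the field in $\cJ$ that Lemma \ref{lem:local} associates with $(\beta h,q)$, the right-hand side is at most $Cr(|\beta|+|q|)$. For small $r$, this field is tangent only if $\beta=0$ and $q=0$. The proof of Proposition \ref{prop:trans} is complete. \qed

\section{Proof of the main results}\label{sec:proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Fix a class $\cS$ and $(u,\pp)\in\cS$, and let $Y$ be given by Proposition \ref{prop:trans}. Let $F$ be spanned by $\dn\cK$ and the traces of the elements of $Y$, and let $N=\dim F$. By \eqref{eq:index}, the $L^2$-orthogonal complement of $Y$ in $\cJ_F$ has dimension $N-d-1$. Let $\mathsf R$ be the orthogonal projection of $L^2(\Omega;\R^m)$ onto this complement. On $\cS$, define
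$$
\Theta(u',\pp'):=(\pp',\mathsf Ru')\in\R^d\times\R^{N-d-1}=\R^{N-1}.
$$
We claim that there are a neighborhood $\mathcal U$ of $(u,\pp)$ in $\cS$ and a constant $C$ such that any two elements of $\mathcal U$ satisfy
\begin{equation}\label{eq:graph}
\|u_1-u_2\|_{H^1(\Omega)}\leq C\big(|\Theta_1-\Theta_2|+\dist(\vp_1-\vp_2,F)\big).
\end{equation}
Here $\vp_i=u_i|_{\partial\Omega}$, and the distance is taken in $H^{1/2}(\partial\Omega)$.

Suppose not. Then there are $(u_l,\pp_l)$ and $(u_l',\pp_l')$ converging to $(u,\pp)$ such that, with $c_l=\|u_l-u_l'\|_{H^1}^{-1}$ and $\psi_l=c_l(u_l-u_l')$,
$$
c_l|\pp_l-\pp_l'|\to0,\qquad\mathsf R\psi_l\to0,\qquad\dist(\psi_l|_{\partial\Omega},F)\to0.
$$
Along a subsequence $\psi_l\rightharpoonup\psi$ in $H^1$. As $F$ is finite-dimensional, the traces converge strongly to an element of $F$. By Lemma \ref{lem:lin}, $\psi\in\cJ_F$. It is tangent, and it lies in $Y$ because $\mathsf R\psi=0$. Hence $\psi=0$.

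So the traces tend to zero. They have extensions $\eta_l\to0$ in $H^1$, supported in a fixed collar of $\partial\Omega$ in which $\psi_l$ is harmonic. By \eqref{eq:mono},
$$
\int D\psi_l:D(\psi_l-\eta_l)=-\int\psi_l\cdot\Delta\psi_l\leq C\int|\psi_l|^2\to0.
$$
Thus $\psi_l\to0$ in $H^1$, although $\|\psi_l\|_{H^1}=1$. This proves \eqref{eq:graph}.

We may assume that $\Theta$ is bounded on $\mathcal U$. Let $\cB_{\mathcal U}$ be the closure in $C^k$ of the set of boundary values of elements of $\mathcal U$. For $\vp\in\cB_{\mathcal U}$, let $\Theta(\vp)$ be a limit point of $\Theta$ along a sequence in $\mathcal U$ whose boundary values tend to $\vp$. By \eqref{eq:graph} and the trace inequality,
\begin{equation}\label{eq:graph2}
\|\vp_1-\vp_2\|_{H^{1/2}}\leq C\big(|\Theta(\vp_1)-\Theta(\vp_2)|+\dist(\vp_1-\vp_2,F)\big)\qquad\forall\vp_1,\vp_2\in\cB_{\mathcal U}.
\end{equation}
On a translate of $F$ the last term vanishes, so there $\vp$ is a Lipschitz function of $\Theta(\vp)\in\R^{N-1}$.

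Since $\cS$ is second countable, it is covered by countably many of the neighborhoods $\mathcal U$, and there are countably many classes. The corresponding sets $\cB_{\mathcal U}$ cover $\cB$. Each of them is closed and meets every translate of its space $F$ in a null set, so it is nowhere dense and shy.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:smooth}]
If $\vp\in\cG\setminus\cB$, the free boundary is compact and all its points are regular. Apply Theorem \ref{thm:FKS}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:path}]
Fix $\vp$ and one of the sets $\cB_{\mathcal U}$, and let
$$
A:=\{(f,t)\in F\times[0,1]:\vp+f+\vp_t\in\cB_{\mathcal U}\}.
$$
By \eqref{eq:graph2}, on $A$ the pair $(f,t)$ is a Lipschitz function of $(\Theta,t)\in\R^N$. So $A$ has finite $N$-dimensional Hausdorff measure, and its fiber over almost every $f\in F$ is finite. The set of those $\vp$ for which $\vp+\vp_t\in\cB_{\mathcal U}$ for infinitely many $t$ is Borel, as $\cB_{\mathcal U}$ is closed. We have just shown that it is null on every translate of $F$, so it is shy. Now take the countable union.
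\end{proof}

\appendix

\section{A weighted inequality in the half-space}\label{app:half}

We prove Lemma \ref{lem:half}. Deducing weighted positivity from a symbol written with Gamma functions is a method familiar from the work of Maz'ya and Eilertsen, see \cite{Eil}.

For complex-valued functions on $S_+$, let $\|\cdot\|$ be the $L^2$ norm, and set
$$
\mathfrak a(\phi,\eta):=\int_{S_+}D_\theta\phi\cdot D_\theta\bar\eta-2n\phi\bar\eta,\qquad L_\tau:=\Delta_\theta+2n+z,\qquad z:=i(n+2)\tau-\tau^2.
$$
By Plancherel's theorem in $t$, it suffices to show that for $\tau\neq0$ and $\phi\in H^1(S_+)$,
\begin{equation}\label{eq:goal}
\mathfrak b_\tau(\phi):=\mathfrak a(\phi,\phi)+\tau^2\|\phi\|^2+2\operatorname{Re}\langle L_\tau\phi,\mathsf P\phi\rangle\geq c\tau^2\|\phi\|^2-C\|L_\tau\phi\|_{-1}^2.
\end{equation}
Here $\|\cdot\|_{-1}$ is dual to the norm $(\|D_\theta\eta\|^2+(1+\tau^2)\|\eta\|^2)^{1/2}$ on $H^1_0(S_+)$. For $\tau^2\geq4n$ this follows from Young's inequality. By conjugation, we may assume that $0<\tau\leq2\sqrt n$.

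Let $\mathcal W\subset H^1(S_+)$ consist of the functions $f_0(\theta_n)+\sum_{i<n}\theta_if_i(\theta_n)$. All the terms in \eqref{eq:goal} split along these $n$ summands and $\mathcal W^\perp$. If $\phi\in\mathcal W^\perp$, then $\mathsf P\phi=0$, and the even reflection of $\phi$ is orthogonal to the spherical harmonics of degree at most one. So $\mathfrak a(\phi,\phi)\geq0$, and \eqref{eq:goal} holds. From now on $\phi\in\mathcal W$, and $\mathcal W^{-1}$ denotes the corresponding subspace of $H^{-1}(S_+)$.

\smallskip
\emph{Step 1: If $L_\tau\phi=0$, then $\mathfrak b_\tau(\phi)\geq c\tau^2\|\phi\|^2$.} We may assume that $\phi=f(\theta_n)$, in which case we set $l=0$, or that $\phi=\theta_if(\theta_n)$, in which case $l=1$. The function $|x|^{2+i\tau}\phi$ is harmonic and smooth on the positive axis. So $f$ solves a Gegenbauer equation, and up to a constant factor
$$
f(y)={}_2F_1\Big(a,b;\frac{a+b+1}2;\frac{1-y}2\Big),\qquad a=l-2-i\tau,\quad b=l+n+i\tau.
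$$
Gauss's formula \cite[(15.4.28)]{NIST} reads
$$
{}_2F_1\Big(a,b;\frac{a+b+1}2;\frac12\Big)=\frac{\sqrt\pi\,\Gamma(\frac{a+b+1}2)}{\Gamma(\frac{a+1}2)\Gamma(\frac{b+1}2)}.
$$
We apply it with $(a,b)$ to compute $f(0)$, and with $(a+1,b+1)$ to compute $f'(0)$. The result is
$$
\mathsf m:=-\frac{f'(0)}{f(0)}=2\mathsf r(a)\mathsf r(b),\qquad\mathsf r(a):=\frac{\Gamma(\frac{a+1}2)}{\Gamma(\frac a2)}=\lim_{J\to\infty}\sqrt J\prod_{j=0}^{J-1}\frac{a+2j}{a+2j+1}.
$$
For an integer $k\geq1$, put
$$
A_k:=\sum_{j\geq0}(-1)^j\arctan\frac\tau{k+j}.
$$
The series is alternating, so $c_k\tau\leq A_k<\pi/2$ in our range of $\tau$. The product formula gives $\arg\mathsf r(b)=A_{n+l}$. For $l=1$, the first three factors in $\mathsf r(a)$ contribute
$$
\frac{(-1-i\tau)(1-i\tau)}{-i\tau}\in-i\R_+.
$$
For $l=0$, the first five contribute
$$
\frac{(-2-i\tau)(-i\tau)(2-i\tau)}{(-1-i\tau)(1-i\tau)}\in-i\R_+.
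$$
In both cases the remaining factors have total argument $A_{3-l}$. Therefore
$$
\arg\mathsf m=-\frac\pi2+\omega,\qquad\omega:=A_{3-l}+A_{n+l}\in[c\tau,\pi).
$$
The outer normal derivative of $\phi$ on $\partial S_+$ is $\mathsf m\phi$. So Green's formula gives
$$
\mathsf m\int_{\partial S_+}|\phi|^2=\mathfrak a(\phi,\phi)-z\|\phi\|^2=\mathfrak b_\tau(\phi)-i(n+2)\tau\|\phi\|^2.
$$
The imaginary part is negative, so $\omega<\pi/2$. Hence
$$
\mathfrak b_\tau(\phi)=(n+2)\tau\|\phi\|^2\tan\omega\geq c\tau^2\|\phi\|^2.
$$

\smallskip
\emph{Step 2: A uniformly bounded right inverse.} The kernel of $L_0:\mathcal W\to\mathcal W^{-1}$ has dimension one in each summand, so it is
$$
\mathcal Z=\Span\{1-n\theta_n^2,\ \theta_1\theta_n,\dots,\theta_{n-1}\theta_n\}.
$$
Moreover $L_0$ is onto. To see this, extend the right-hand side to the sphere, modify it in the lower hemisphere so that it is orthogonal to the harmonics of degree two, solve, restrict, and project onto $\mathcal W$. By perturbation, $L_\tau$ has a uniformly bounded right inverse for small $\tau$. For the other values of $\tau$ we solve the Dirichlet problem, which is possible since $\operatorname{Im}z\neq0$.

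\smallskip
\emph{Step 3: Conclusion.} Let $\phi'$ be the component of $\phi$ that is $L^2$-orthogonal to $\mathcal Z$, and put
$$
\|\phi\|_\tau^2:=\|\phi'\|_{H^1}^2+\tau^2\|\phi\|^2.
$$
The function $1-n\theta_n^2$ satisfies the Neumann condition, so $\mathfrak a(1-n\theta_n^2,\cdot)=0$. Also $\mathfrak a(\mathsf P\phi,\mathsf P\phi)=0$. Hence
$$
\mathfrak a(\phi,\phi)=\mathfrak a(\phi',\phi')+2\operatorname{Re}\mathfrak a(\phi',\mathsf P\phi),\qquad\langle L_\tau\phi,\mathsf P\phi\rangle=-\mathfrak a(\phi',\mathsf P\phi)+z\|\mathsf P\phi\|^2.
$$
The cross terms cancel in $\mathfrak b_\tau$, and
$$
\mathfrak b_\tau(\phi)=\mathfrak a(\phi',\phi')+\tau^2\|\phi\|^2-2\tau^2\|\mathsf P\phi\|^2.
$$
So $\mathfrak b_\tau$ is a Hermitian form that is bounded for $\|\cdot\|_\tau$, uniformly in $\tau$.

By Step 2 we can write $\phi=\phi_0+\phi_1$, with $L_\tau\phi_0=0$ and $\|\phi_1\|_\tau\leq C\|L_\tau\phi\|_{-1}$. As $L_0\phi_0'=-z\phi_0$, Step 2 also gives $\|\phi_0'\|_{H^1}\leq C\tau\|\phi_0\|$. Step 1 therefore shows that $\mathfrak b_\tau(\phi_0)\geq c\|\phi_0\|_\tau^2$. By Young's inequality, $\mathfrak b_\tau(\phi)\geq c\|\phi\|_\tau^2-C\|\phi_1\|_\tau^2$, which implies \eqref{eq:goal}. \qed

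\section{Convergence to the blowup}\label{app:rate}

We prove Lemma \ref{lem:rate}. We use the monotonicity formulas of Weiss \cite{Wei} and Monneau \cite{Mon}, and an argument from \cite{FS}.

Normalize $g(0)=1$, and put $w_r=r^{-2}w(r\,\cdot)$ and $\dot w_r=x\cdot Dw_r-2w_r$. Let $\mathcal P$ be the set of quadratic forms $p'\geq0$ with $\Delta p'=1$. As $\Lambda$ has density zero at the origin, $w_r$ converges in $C^1_{loc}$ to some $p\in\mathcal P$ along a sequence $r\to0$. For $p'\in\mathcal P$, set
$$
H(r,p'):=\int_{\partial B_1}(w_r-p')^2,\qquad W(r):=\int_{B_1}|D(w_r-p')|^2-2H(r,p').
$$
The function $W$ does not depend on $p'$, since two elements of $\mathcal P$ differ by a harmonic quadratic form. We have $\Delta(w_r-p')=-\chi_{\{w_r=0\}}+O(r)$ in $B_1$, and $\dot w_r=0$ on $\{w_r=0\}$. Differentiating,
$$
rW'(r)\geq2\int_{\partial B_1}\dot w_r^2-Cr,\qquad r\partial_rH(r,p')\geq2W(r)-Cr.
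$$
It follows that $W(0^+)=0$, that $W(r)\geq-Cr$, and that $H(r,p')+Cr$ is nondecreasing. Hence $H(r):=H(r,p)\to0$, and $w=p+o(|x|^2)$.

Now let $p=x_n^2/2$. We claim that there is $\theta<1$ such that $H(r)\leq\theta H(2r)+r^{1/2}$ for all small $r$. Then $H$ decays like a power of $r$, and the lemma follows by interpolation with the Lipschitz bound for $w_r-p$.

If the claim fails, there are $r_l\to0$ such that $H_l:=H(r_l)\geq r_l^{1/2}$ and $H(2r_l)-H_l\leq o(H_l)$. The two differential inequalities give
$$
W(r_l)\leq o(H_l),\qquad\int_0^{r_l}\int_{\partial B_1}\dot w_r^2\,\frac{dr}r=o(H_l).
$$
So $H_l^{-1/2}(w_{r_l}-p)$ is bounded in $H^1(B_1)$. It subconverges to a $2$-homogeneous function $q$ with $\int_{\partial B_1}q^2=1$. The measure $\Delta q$ is nonpositive and supported on $\{x_n=0\}$, and $q\geq0$ on that hyperplane.

For radial $\eta\in C_c^\infty(B_1\setminus\{0\})$, homogeneity gives $\langle\Delta q,\eta\,(|x|^2-nx_n^2)\rangle=0$. As $|x|^2-nx_n^2$ is positive on the hyperplane away from the origin, $q$ is harmonic. Thus $q=x\cdot Ax$ with $\operatorname{tr}A=0$ and $A_{nn}=-\sum_{i<n}A_{ii}\leq0$.

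Finally, $H(r_l,p')+Cr_l\geq\int_{\partial B_1}(p-p')^2$. Expanding the square and dividing by $H_l^{1/2}$, we get $\int_{\partial B_1}q\,(p-p')\geq0$ for all $p'\in\mathcal P$. The choice $p'=(\xi\cdot x)^2/2$ gives $\xi\cdot A\xi\leq A_{nn}\leq0$ for every unit vector $\xi$. Since $A$ is traceless, $A=0$, a contradiction. \qed

\end{document}
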